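\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url,mathtools,microtype}
\usepackage[text={144mm,220mm},centering]{geometry}
\title{Bounding angles between algebraic points on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\makeatletter
\def\subsection{\@startsection{subsection}{2}%
  \z@{.5\linespacing\@plus.7\linespacing}{.3\linespacing}%
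  {\normalfont\bfseries}}
\makeatother

\begin{document}

\begin{abstract}
Let $C$ be a curve of genus $g \geq 3$ over a number field, mapped canonically to its Jacobian. We show that for every $\epsilon > 0$, the N\'eron-Tate pairing satisfies
\[ |\langle x,y \rangle| \leq \left( \frac{6g^2+2g+1}{9g^2-6g} + \epsilon \right) |x|\,|y| \]
for all pairs of algebraic points outside a proper Zariski closed subset of $C \times C$. In particular such points make an angle of more than $14^{\circ}$. In contrast with the inequalities of Mumford and Vojta, nothing is assumed about the heights of $x$ and $y$. We deduce the small-height strengthening of the Zilber-Pink conjecture for the degenerate surface $C \times C$ when the Jacobian has endomorphism ring $\Z$. We also give an application to the ramification of algebraic points, which Viray and Vogt had obtained conditionally.
\end{abstract}

\maketitle

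\section*{Notation}
\noindent
Throughout, $C$ is a smooth, projective, geometrically connected curve of genus $g \geq 2$ over a number field $K \subset \Qb$, with Jacobian $J$ and canonical bundle $\omega$. If $C_{\Qb}$ is hyperelliptic, $\iota$ is the hyperelliptic involution; otherwise $\iota$ is the identity. Heights are absolute and logarithmic. Implied constants may depend on $C$.

Let $\Theta$ be a symmetric line bundle on $J$ that is algebraically equivalent to twice a theta divisor. Its N\'eron-Tate height defines a Galois invariant inner product $\langle \cdot,\cdot \rangle$ and norm $|\cdot|$ on $J(\Qb) \otimes \R$. Put
\[ j\colon C \to J, \qquad x \mapsto (2g-2)x - \omega. \]
In norms, inner products and linear combinations, a point $x \in C(\Qb)$ stands for the vector $j(x)/(2g-2)$. We call $x$ \textbf{torsion} if $|x| = 0$. For $0 < \kappa < 1$, put
\[ \Ss(\kappa) \coloneqq \{ (x,y) \in C(\Qb)^2 : |\langle x,y \rangle| > \kappa\, |x|\,|y| \}. \]

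\section{Introduction}

\subsection{Known bounds on the angle}
\noindent
Points of large height on $C$ tend to point in different directions. Mumford \cite{Mumford65} showed that distinct points of large and nearly equal height satisfy $\langle x,y \rangle \leq (1/g + \epsilon)|x||y|$. Vojta \cite{Vojta91} showed that
\[ \langle x,y \rangle \leq (1/\sqrt{g}+\epsilon)\,|x|\,|y| \qquad \text{if } |x| \geq c_1 \text{ and } |y| \geq c_2|x|, \]
and deduced the Mordell conjecture. Explicit inequalities of this kind are given in \cite{Remond00,YYZ26}. In all of these results both points must lie above a threshold, and infinitely many algebraic points lie below it.

Below the threshold one has information about distances. By the Bogomolov conjecture, proved by Ullmo \cite{Ullmo98} and generalized by Zhang \cite{Zhang98}, there are finitely many torsion points, and there is $e_0 > 0$ with
\begin{equation}
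\label{BOGEQ}
|x| \geq e_0 \quad \text{for every nontorsion } x \in C(\Qb).
\end{equation}
The gap principles of \cite{DGH21,Kuhne21,Yuan21} bound the number of points in any small ball. They do not compare the directions of two points of different sizes. For instance, they allow infinitely many pairs with $|x|$ bounded and $y \in \Z x$, $y \neq \pm x$.

Such pairs are the business of the Zilber-Pink conjecture. Let $A$ be an abelian variety over $\Qb$, equipped with a N\'eron-Tate norm. Let $X \subset A$ be an irreducible subvariety that lies in no proper algebraic subgroup, and let $\Sigma$ be the union of the algebraic subgroups of codimension greater than $\dim X$.

\begin{conj}
\label{ZPCONJ}
The set $X \cap \Sigma$ is not Zariski dense in $X$.
\end{conj}
\noindent
A stronger statement, which also contains the Bogomolov conjecture, is expected; see Viada \cite{Viada09}.

\begin{conj}
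\label{BZPCONJ}
There is $\epsilon > 0$ such that $X \cap (\Sigma + \{u \in A(\Qb) : |u| \leq \epsilon\})$ is not Zariski dense in $X$.
\end{conj}
\noindent
Habegger and Pila \cite{HP16} proved Conjecture \ref{ZPCONJ} for curves. In higher dimension the methods of \cite{Remond09,Viada09,HP16} rest on an upper bound for the height. This is available when $X$ is \emph{nondegenerate}, i.e., when its image in each quotient of $A$ has the largest possible dimension. The surface $j(C) \times j(C) \subset J^2$ is degenerate, since it projects onto a curve. The corresponding problem for two curves in a torus includes a question of Levin, studied by Bays and Habegger \cite{BH15}.

Viray and Vogt \cite{VV26} recently met products of curves in their work on the ramification of algebraic points. They isolate the part of Conjecture \ref{ZPCONJ} that concerns relations $\sum e_i x_i = 0$ with integer coefficients, and they record it as open already for surfaces in the square of a simple abelian threefold.

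\subsection{Bounds with no condition on the height}
\noindent
Our main result removes the threshold. For $g \geq 3$, put
\[ \kappa_g \coloneqq \frac{6g^2+2g+1}{9g^2-6g}. \]
Thus $\kappa_3 = 61/63$, $\kappa_4 = 7/8$, and $\kappa_g$ decreases to $2/3$.

\begin{thm}
\label{THM1}
Suppose $g \geq 3$ and $\kappa_g < \kappa < 1$. Then $\Ss(\kappa)$ is not Zariski dense in $C \times C$.
\end{thm}
\noindent
Some comments are in order.
\begin{itemize}
\item Since $\cos 14^{\circ} > 61/63$, the angle $14^{\circ}$ works for every curve of genus at least $3$. We do not claim that $\kappa_g$ is optimal.
\item No such result holds in genus $2$. There the difference map $C \times C \to J$ is surjective, so the pairs with $x - y$ of finite order are Zariski dense.
\item The diagonal and the graph of $\iota$ are always exceptional, and other curves can be. If $\sigma$ is a bielliptic involution, then $x + \sigma x = 0$ for infinitely many $x$.
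\end{itemize}
When $J$ has no elliptic factor, we can pass from nondensity to finiteness, at the cost of a constant depending on $C$.

\begin{thm}
\label{THM2}
Suppose that $g \geq 3$ and that $J_{\Qb}$ contains no elliptic curve. There is $\kappa < 1$ such that $\Ss(\kappa)$ contains only finitely many pairs $(x,y)$ with $y \notin \{x, \iota x\}$.
\end{thm}

\begin{thm}
\label{THM3}
Let $C$ be as in Theorem \ref{THM2}.
\begin{itemize}
\item[a)] There is $c > 0$ such that all but finitely many pairs of nontorsion points $(x,y)$ with $y \notin \{x,\iota x\}$ satisfy
\[ |ax+by|^2 \geq c\,(a^2+b^2) \quad \text{for all } a,b \in \R. \]
\item[b)] If $\End J_{\Qb} = \Z$, then Conjecture \ref{BZPCONJ} holds for $j(C) \times j(C) \subset J^2$.
\end{itemize}
\end{thm}
\noindent
Following \cite{VV26}, call a pair $(e_1,e_2)$ of positive integers \textbf{unlikely} if only finitely many primes $\mathfrak{p}$ of $K$ have the following property: in the residue field of some closed point of $C$, we have $\mathfrak{p} = \mathfrak{P}_1^{e_1} \mathfrak{P}_2^{e_2}$ with $\mathfrak{P}_1 \neq \mathfrak{P}_2$ of residue degree $1$. For geometrically simple $J$, Viray and Vogt derive a statement of the next kind from the Zilber-Pink conjecture.

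\begin{thm}
\label{THM4}
Let $C$ be as in Theorem \ref{THM2}. Suppose that $J(K)$ is finite, that $C$ has a $K$-rational divisor of degree $1$, and that $C(K) = \varnothing$. Then there are finitely many subgroups of $\Z^2$, none containing $(1,0)$, outside of which every pair of positive integers is unlikely. In particular, for some $m \in \Z^+$, every pair congruent to $(1,0)$ modulo $m$ is unlikely.
\end{thm}

\begin{remark}
We recall an announcement by OpenAI in 2026 of a proof of Conjecture \ref{ZPCONJ}, but we have not been able to confirm or consult it, and we do not use it. Conjecture \ref{ZPCONJ} gives another route to Theorem \ref{THM4}. It concerns only exact relations, whereas Theorems \ref{THM1}, \ref{THM2} and \ref{THM3} constrain linearly independent points as well. We do not prove Conjecture \ref{BZPCONJ} for general $X$.
\end{remark}

\subsection{Strategy of the proofs}
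\noindent
The framework is Vojta's. Given $(x,y) \in \Ss(\kappa)$ with $|y| \approx \rho|x|$, one writes down a line bundle on $C \times C$ whose height at $(x,y)$ is at most $-\delta\rho|x|^2$. One then finds a section of small norm, and shows that it cannot vanish to high order at $(x,y)$. The threshold on $|x|$ enters at two places.

First, Siegel's lemma gives sections whose logarithmic norm is $O(\rho)$ per tensor power, and this swamps the gain unless $|x|$ is large. In \S 2 we show that when $g \geq 3$ there is no such loss: with canonical metrics, there are sections of norm at most $1$, whatever the value of $\rho$ (Theorem \ref{SMALLTHM}). Here we use Yuan's arithmetic Siu inequality, which was brought into Vojta's method in \cite{Yuan25,YYZ26}.

Second, Roth's lemma requires points of large height. For a nonzero $F \in \Qb[X,Y]$ of bidegree at most $(D_1,D_2)$, its \textbf{index} at a point is the least value of $i_1/D_1 + i_2/D_2$ for which $\partial_X^{i_1}\partial_Y^{i_2}F$ does not vanish there. We write $h(F)$ for the projective height of its coefficients.

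\begin{thm}[Roth's lemma {\cite[Lemma 6.3.7]{BG06}}]
\label{ROTHTHM}
Let $0 < \theta \leq 1/2$ and $\alpha,\beta \in \Qb$. If $D_2 \leq \theta D_1$ and
\[ \min(D_1 h(\alpha), D_2 h(\beta)) \geq \theta^{-1}(h(F) + 8D_1), \]
then $F$ has index at most $4\sqrt{\theta}$ at $(\alpha,\beta)$.
\end{thm}
\noindent
By Northcott's theorem, distinct points of bounded height have large Galois orbits, and for these we use the following result instead.

\begin{thm}[Dyson's lemma \cite{Bombieri82,EV84}]
\label{DYSONTHM}
Let $0 < \tau \leq 1$ and $D_2 \leq D_1$. Suppose $F$ has index at least $\tau$ at $m \geq 2$ points, whose first coordinates are distinct and whose second coordinates are distinct. Then
\[ m\tau^2/2 \leq 1 + (m-2)D_2/D_1. \]
\end{thm}
\noindent
The use of conjugate points in Dyson's lemma is classical; see \cite{Bombieri82,Vojta92}. One case is left over, in which $x$ has many conjugates and $y$ has few, and it yields to averaging (\S 3.1). We combine these arguments in \S 3.2 to prove Theorem \ref{THM1}. In \S 3.3 we examine the exceptional curves and prove Theorem \ref{THM2}. Theorems \ref{THM3} and \ref{THM4} are deduced in \S 3.4.

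\section{Small sections on the square of the curve}

\subsection{Statement of the small section theorem}
\noindent
From now on $g \geq 3$. Until \S 3.4 we are free to enlarge $K$, and we assume that it is totally imaginary and that $C$ has semistable reduction.

We use adelic $\Q$-line bundles in the sense of \cite{Zhang95,YZ17}, written additively. Arithmetic intersection numbers are divided by $[K:\Q]$. On a surface, $A \cdot B$ is the intersection number of the underlying line bundles, while triple products are arithmetic. A section is \textbf{small} if it is nonzero, is defined over $K$, and has supremum norm at most $1$ at every place. Thus
\begin{equation}
\label{SMALLEQ}
h_A(z) \geq 0 \quad \text{if a positive multiple of $A$ has a small section not vanishing at $z$.}
\end{equation}
Let $p_1,p_2\colon C \times C \to C$ be the projections. For $N$ on $C$, put $N_i = p_i^*N$. In \S 2.2 we define $L$ on $C$ and $P$ on $C \times C$ with
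\[ h_L(x) = |x|^2, \qquad h_P(x,y) = \langle x,y \rangle. \]

\begin{thm}
\label{SMALLTHM}
Let $\varepsilon$ be a rational number with $0 < \varepsilon < 1 - \kappa_g$. For every rational $\rho \geq 1$ and every $\sigma \in \{\pm 1\}$, some positive multiple of
\[ V_{\rho,\sigma} \coloneqq (1-\varepsilon)(\rho L_1 + \rho^{-1}L_2) - 2\sigma P \]
has a small section.
\end{thm}

\subsection{Arakelov theoretic preliminaries}
\noindent
We need two general results. In both, $X$ is a smooth projective variety over $K$.

\begin{thm}[Yuan \cite{Yuan08}; see {\cite[Thm. 5.2.2]{YZ21}}]
\label{SIUTHM}
Let $n = \dim X$, and let $A,B$ be nef adelic $\Q$-line bundles on $X$. If $A^{n+1} > (n+1)A^nB$, then a positive multiple of $A - B$ has a small section.
\end{thm}

\begin{thm}[Yuan-Zhang {\cite[Thm. 1.3]{YZ17}}]
\label{HODGETHM}
Suppose $\dim X = 2$. Let $N$ be nef with big underlying bundle, and let $M$ be integrable with $M \cdot N = 0$. Then $M^2N \leq 0$.
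\end{thm}
\noindent
Give $\Theta$ its canonical metric, for which it is nef. Give $\omega$, and the line bundle $\Delta$ of the diagonal, Zhang's admissible metrics \cite{Zhang93,Zhang10}. Put $\xi = \omega/(2g-2)$. Let $w$ be the Deligne pairing of $\xi$ with itself. This is an adelic $\Q$-line bundle on $\operatorname{Spec} K$, and we also write $w$ for its pullbacks and for its degree. By \cite{Zhang93} and \cite{Ullmo98}, we have $w > 0$. Define
\[ L \coloneqq 2g\xi - w, \qquad P \coloneqq \xi_1 + \xi_2 - \Delta - w. \]
Then $\deg L = 2g$, and the arithmetic self-intersection of $L$ is
\[ \ell \coloneqq 4g(g-1)w > 0. \]

By \cite[Thm. 2.10]{Yuan21}, we have $j^*\Theta = (2g-2)^2L$, and the pullback of $\Theta$ under the difference map is $2\Delta + \omega_1 + \omega_2 = L_1 + L_2 - 2P$. By the theorem of the cube, for $a,b \in \Z$ the pullback of $\Theta$ under $(x,y) \mapsto aj(x) + bj(y)$ is therefore
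\begin{equation}
\label{CUBEEQ}
(2g-2)^2\,(a^2L_1 + 2abP + b^2L_2).
\end{equation}
This gives the formulas for $h_L$ and $h_P$. It also shows that $L$ and $\rho L_1 + \rho^{-1}L_2 \pm 2P$ are nef for all rational $\rho > 0$.

\begin{lemma}
\label{NUMBERSLEMMA}
Let $i,i' \in \{1,2\}$.
\begin{itemize}
\item[a)] We have $L_i \cdot L_i = L_i \cdot P = 0$, \ $L_1 \cdot L_2 = 4g^2$ and $P \cdot P = -2g$.
\item[b)] We have $L_i^3 = L_iL_{i'}P = 0$, \ $L_1^2L_2 = L_1L_2^2 = 2g\ell$ and $L_iP^2 = -\ell$.
\item[c)] We have $|P^3| \leq \left(1 + \frac{1}{2g}\right)\ell$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $[A,B]$ for the Deligne pairing along $p_1$. The normalization of the admissible metrics gives
\[ [\Delta,\Delta] = -\omega, \qquad [\Delta,\xi_2] = \xi, \qquad [\xi_2,\xi_2] = w; \]
see \cite{Zhang93} or \cite[\S 2 and Appendix A]{Yuan21}. Moreover $[N_1,B] = dN$ if $B$ has degree $d$ on the fibers. Since $P = (\xi_2 - \Delta) + p_1^*(\xi - w)$ has degree $0$ on the fibers, we find
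\[ [P,P] = w - 2\xi - \omega = -L, \qquad [P,\xi_2] = (w - \xi) + (\xi - w) = 0. \]
Hence $[P,L_2] = 0$. Also $[P,L_1] = [L_1,L_1] = 0$ and $[L_1,L_2] = 2gL$. Taking degrees, and using the symmetry of the two factors, gives a). Intersecting with $L$ gives b).
\medskip

\noindent c) Put $Q = L_1 + L_2$. For $\sigma = \pm 1$, put $N = Q + 2\sigma P$ and $M = P + \frac{\sigma}{2g}Q$. Then $N$ is nef, $N \cdot N = 8g^2 - 8g > 0$ and $M \cdot N = 0$. By b) we have $Q^3 = 12g\ell$, $Q^2P = 0$ and $QP^2 = -2\ell$. So Theorem \ref{HODGETHM} gives
\[ 0 \geq M^2N = 2\sigma P^3 + \left(1 + \frac{2}{g}\right)QP^2 + \frac{Q^3}{4g^2} = 2\sigma P^3 - \left(2 + \frac{1}{g}\right)\ell. \qedhere \]
\end{proof}

\begin{remark}
Lemma \ref{NUMBERSLEMMA} is not new. Such intersection numbers were computed by Zhang \cite{Zhang10} and de Jong \cite{deJong18}. Up to sign, $P^3$ is the height of the canonical Gross-Schoen cycle, and part c) amounts to the nonnegativity of Zhang's invariant $\varphi$ together with an inequality of Wilms \cite{Wilms22}.
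\end{remark}

\subsection{Proof of Theorem \ref{SMALLTHM}}
\noindent
Put $Q = \rho L_1 + \rho^{-1}L_2$, $M = Q - 2\sigma P$ and $S = \rho + \rho^{-1}$. Then $M$ and $Q$ are nef, and $V_{\rho,\sigma} = M - \varepsilon Q$. By Lemma \ref{NUMBERSLEMMA}b) we have $Q^3 = 6gS\ell$, $Q^2P = 0$ and $QP^2 = -S\ell$. Therefore
\[ M^3 = (6g-12)S\ell - 8\sigma P^3, \qquad M^2Q = (6g-4)S\ell. \]
Since $S \geq 2$, Lemma \ref{NUMBERSLEMMA}c) gives $8|P^3| \leq (4 + 2/g)S\ell$. Thus
\begin{align*}
M^3 - 3\varepsilon M^2Q &\geq \left(6g - 16 - \frac{2}{g} - (18g-12)\varepsilon\right)S\ell \\
&= (18g-12)(1 - \kappa_g - \varepsilon)S\ell > 0,
\end{align*}
and Theorem \ref{SIUTHM} applies. \qed

\subsection{Two consequences}
\noindent
Fix $\varepsilon$ as in Theorem \ref{SMALLTHM}. We always take the multiplier $k$ so divisible that $kV_{\rho,\sigma}$ is the sum of an integral combination of $\omega_1,\omega_2,\Delta$ and an adelic line bundle pulled back from $\operatorname{Spec} K$. The three coefficients are $O(k\rho)$.

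Let $s$ be a nonzero section of $kV_{\rho,\sigma}$. Near $z = (x,y)$, choose a frame $e$ and local parameters $t_1$ at $x$ and $t_2$ at $y$, and write $s = \sum a_{i_1i_2}t_1^{i_1}t_2^{i_2}\,e$. Put
\[ \ind(s,z) \coloneqq \min \left\{ \frac{i_1}{k\rho} + \frac{i_2}{k\rho^{-1}} : a_{i_1i_2} \neq 0 \right\}. \]
The next lemma extends (\ref{SMALLEQ}) to sections that vanish at $z$. It is essential for us that $\eta$ can be taken arbitrarily small.

\begin{lemma}
\label{INDEXLEMMA}
For each $\eta > 0$ there is $c(\eta) > 0$, independent of $\rho$, $\sigma$ and $k$, such that for every small section $s$ of $kV_{\rho,\sigma}$ and every $z = (x,y) \in C(\Qb)^2$, we have
\[ h_{V_{\rho,\sigma}}(z) \geq -\eta\rho - c(\eta)\ind(s,z)\left(\rho(|x|^2+1) + \rho^{-1}(|y|^2+1)\right). \]
\end{lemma}
\begin{proof}
Step 1: Let $(i_1,i_2)$ attain the minimum. Then $a_{n_1n_2} = 0$ for all other pairs with $n_1 \leq i_1$ and $n_2 \leq i_2$. It follows that
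\[ u \coloneqq a_{i_1i_2}\, e(z) \otimes dt_1^{\,i_1} \otimes dt_2^{\,i_2} \]
does not depend on the frame or on the parameters, even if these are only analytic. It is a nonzero element of the fiber of $kV_{\rho,\sigma} + i_1\omega_1 + i_2\omega_2$ at $z$, defined over $K' = K(x,y)$. We bound its norm at each place $v$ of $K'$, using absolute values that extend the standard ones on $\Q$.
\medskip

\noindent Step 2: Let $v$ be finite. The points $x$ and $y$ reduce to smooth points of the minimal regular model of $C$ over $K'_v$. Their residue classes are open unit discs, and we take for $t_1,t_2$ coordinates on these discs. The admissible metrics differ from the model metrics by bounded functions that factor through the reduction graph (or its square), and each disc maps to a single point of the graph. So on the bidisc we can choose a frame $e$ of constant norm. Moreover $\|dt_1\|_v, \|dt_2\|_v \leq c_v$, where $c_v$ depends only on the place of $K$ below $v$, and $c_v = 1$ at places of good reduction. Since $\|s\|_v \leq 1$, the ultrametric Cauchy inequality gives
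\[ \|u\|_v \leq c_v^{\,i_1+i_2}. \]

\noindent Step 3: Let $v$ be infinite, and let $\eta' > 0$. By compactness, we can choose around each point of $C(\C)$ a coordinate disc $|t| < 1$ centered there, with the following properties. At the center we have $\|dt\|_v \leq c'(\eta')$. On the product of any two of the discs, each of $\omega_1,\omega_2,\Delta$ has a holomorphic frame whose logarithmic norm varies by at most $\eta'$. We obtain a frame $e$ whose logarithmic norm varies by $O(k\rho\eta')$. If $\eta'$ is small enough in terms of $\eta$, Cauchy's inequality gives
\[ \|u\|_v \leq \exp(k\rho\eta)\, c'(\eta')^{i_1+i_2}. \]

\noindent Step 4: Summing $-\log\|u\|_v$ over all places with the usual weights, we get
\[ k\,h_{V_{\rho,\sigma}}(z) + i_1h_{\omega}(x) + i_2h_{\omega}(y) \geq -k\rho\eta - O_{\eta}(i_1+i_2). \]
To conclude, use $h_{\omega}(x) = \frac{g-1}{g}(|x|^2 + w)$, together with $i_1 \leq k\rho\ind(s,z)$ and $i_2 \leq k\rho^{-1}\ind(s,z)$.
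\end{proof}
\noindent
Next we turn small sections into polynomials. Two sections of $\omega$ without a common zero define a morphism $f\colon C \to \PP^1$ over $K$, of degree $2g-2$, with $f^*\OO(1) = \omega$. Fix such an $f$. Call $x$ \textbf{ordinary} if $f(x)$ is neither $\infty$ nor a branch value. Put
\[ \lambda \coloneqq 8g(g-1)(1-\varepsilon). \]

\begin{lemma}
\label{POLYLEMMA}
For every rational $\rho \geq 1$, there are $k \in \Z^+$, small sections $s_{\sigma}$ of $kV_{\rho,\sigma}$ for $\sigma = \pm 1$, and a nonzero $F \in K[X,Y]$ of bidegree at most $(D_1,D_2) = (\lambda k\rho, \lambda k\rho^{-1})$, with the following properties.
\begin{itemize}
\item[a)] We have $h(F) = O(D_1)$, uniformly in $\rho$.
\item[b)] If $x$ and $y$ are ordinary, then for either sign $\sigma$, the index of $F$ at $(f(x),f(y))$ is at least $\lambda^{-1}\ind(s_{\sigma},(x,y))$.
\end{itemize}
\end{lemma}
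\begin{proof}
Theorem \ref{SMALLTHM} provides the sections, and after taking powers the same $k$ serves for both. In the product $s = s_1s_{-1}$ the terms involving $P$ cancel. So $s$ is a section of $a_1\omega_1 + a_2\omega_2 = (f \times f)^*\OO(a_1,a_2)$, where
\[ (a_1,a_2) = \frac{2g(1-\varepsilon)k}{g-1}\,(\rho,\rho^{-1}). \]
Let $F$ be the norm of $s$ under the finite flat map $f \times f$, which has degree $(2g-2)^2$. This is a nonzero section of $\OO(D_1,D_2)$.

The admissible metric on $\omega$ and the pullback of the standard metric on $\OO(1)$ agree at almost all places, and their ratio is bounded at the others. Hence the supremum of $\log|F|_v$ on the closed unit bidisc is at most $O(D_1)$ for $v$ in a fixed finite set, and at most $0$ for all other $v$. This supremum also bounds the logarithms of the coefficients, which proves a).

The map $f \times f$ is \'etale over $(f(x),f(y))$. Near that point $F$ is thus a product of regular local branches of $s$, one of which is the expansion of $s$ at $(x,y)$. Weighted orders of vanishing are nonnegative and add under multiplication, which proves b).
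\end{proof}

\section{The proofs of Theorems \ref{THM1}, \ref{THM2}, \ref{THM3} and \ref{THM4}}

\subsection{An averaging lemma}

\begin{lemma}
\label{AVERAGELEMMA}
Let $x,y \in C(\Qb)$ be nontorsion, and suppose $m = [K(x,y):K(y)] \geq 2$. Then
\[ \frac{\langle x,y \rangle^2}{|x|^2|y|^2} \leq \frac{1}{g} + O\left(\frac{\log m}{m}\right). \]
\end{lemma}
\begin{proof}
Let $x_1,\dots,x_m$ be the conjugates of $x$ over $K(y)$. We claim that
\begin{equation}
\label{ELKIESEQ}
\sum_{a \neq b} h_{\Delta}(x_a,x_b) \geq -O(m\log m).
\end{equation}
At an infinite place, the corresponding local inequality is Elkies's bound for the Arakelov Green function \cite[Ch. VI, Thm. 5.1]{Lang88}. At a finite place, the local term is a nonnegative intersection multiplicity plus a value of the admissible Green function of the reduction graph. That function is a bounded, positive semidefinite kernel, so its off-diagonal sum is at least $-O(m)$. It vanishes at places of good reduction. This proves (\ref{ELKIESEQ}).

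The definitions of $L$ and $P$ give
\[ \langle x_a,x_b \rangle = \frac{|x|^2 + w}{g} - w - h_{\Delta}(x_a,x_b) \leq \frac{|x|^2}{g} - h_{\Delta}(x_a,x_b). \]
So the mean $\bar{x}$ of the $x_a$ satisfies $|\bar{x}|^2 \leq (1/g + 1/m)|x|^2 + O(m^{-1}\log m)$. By Galois invariance, $\langle x,y \rangle = \langle \bar{x},y \rangle$. Now apply the Cauchy-Schwarz inequality and (\ref{BOGEQ}).
\end{proof}

\subsection{Bounding the angle}
\noindent
We prove Theorem \ref{THM1}. Choose a rational $\varepsilon$ with $\kappa_g < 1 - \varepsilon < \kappa$, and put $\delta = \kappa - (1-\varepsilon)$.
\medskip

\noindent Step 0: Suppose $\Ss(\kappa)$ is Zariski dense. There are only countably many curves in $C \times C$ over $\Qb$, so $\Ss(\kappa)$ contains a sequence $z_n = (x_n,y_n)$ with only finitely many terms on each curve. In particular, no point occurs infinitely often as $x_n$ or as $y_n$. These properties pass to subsequences, which we will take freely. We may assume that $x_n$ and $y_n$ are ordinary, that $e_0 \leq |x_n| \leq |y_n|$, and that $\langle x_n,y_n \rangle$ has constant sign $\sigma$.

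For rational $\rho \geq 1$, writing $q = |y_n|/(\rho|x_n|)$, we have
\[ h_{V_{\rho,\sigma}}(z_n) \leq \rho|x_n|^2\left((1-\varepsilon)(1+q^2) - 2\kappa q\right). \]
The last factor equals $-2\delta$ at $q = 1$. Hence
\begin{equation}
\label{NEGEQ}
h_{V_{\rho,\sigma}}(z_n) \leq -\delta\rho|x_n|^2 \quad \text{whenever $q$ is sufficiently close to $1$.}
\end{equation}

\noindent Step 1: We show that $|y_n|/|x_n| \to \infty$. If not, we may assume that this ratio converges. For a fixed rational $\rho \geq 1$ close to the limit, (\ref{NEGEQ}) then holds for all large $n$. By Theorem \ref{SMALLTHM}, a multiple of $V_{\rho,\sigma}$ has a small section. By (\ref{SMALLEQ}), this section vanishes at $z_n$ for all large $n$, contrary to the choice of the sequence.
\medskip

\noindent Step 2: Let $\rho_n$ be an integer nearest to $|y_n|/|x_n|$. Then $\rho_n \to \infty$, and (\ref{NEGEQ}) holds with $\rho = \rho_n$ for large $n$. Apply Lemma \ref{POLYLEMMA} with $\rho = \rho_n$, obtaining a section $s_{\sigma,n}$ and a polynomial $F_n$ of bidegree at most $(D_{1,n},D_{2,n})$. Since $|x_n| \geq e_0$, we have
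\[ \rho_n(|x_n|^2+1) + \rho_n^{-1}(|y_n|^2+1) = O(\rho_n|x_n|^2). \]
Now compare (\ref{NEGEQ}) with Lemma \ref{INDEXLEMMA}, taking $\eta = \delta e_0^2/2$. We find that $\ind(s_{\sigma,n},z_n)$ is bounded away from $0$. Put $\alpha_n = f(x_n)$ and $\beta_n = f(y_n)$. By Lemma \ref{POLYLEMMA}b), there is $\tau \in (0,1]$ such that for all large $n$,
\begin{equation}
\label{TAUEQ}
F_n \text{ has index at least } \tau \text{ at } (\alpha_n,\beta_n).
\end{equation}
Note also that $D_{2,n}/D_{1,n} = \rho_n^{-2} \to 0$.
\medskip

\noindent Step 3: We show that $|x_n|$ is bounded. If not, we may assume $|x_n| \to \infty$. We have $h(f(x)) = \frac{g-1}{g}|x|^2 + O(1)$, and $\rho_n^{-2}|y_n|^2 \sim |x_n|^2$. Therefore
\[ \frac{\min(D_{1,n}h(\alpha_n),\, D_{2,n}h(\beta_n))}{D_{1,n}} \to \infty. \]
Since $h(F_n) = O(D_{1,n})$, Theorem \ref{ROTHTHM} applies for any fixed $\theta$ once $n$ is large. Taking $4\sqrt{\theta} < \tau$ contradicts (\ref{TAUEQ}).
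\medskip

\noindent Step 4: By Step 3 and Northcott's theorem, $[K(x_n):K] \to \infty$. We show that also $[K(y_n):K] \to \infty$. If not, then $[K(x_n,y_n):K(y_n)] \to \infty$ along a subsequence, and Lemma \ref{AVERAGELEMMA} gives $\kappa^2 \leq 1/g \leq 1/3$. This is impossible, as $\kappa > 2/3$.
\medskip

\noindent Step 5: By Step 4, the degrees $d_n$ and $d_n'$ of $\alpha_n$ and $\beta_n$ over $K$ both tend to infinity. Fix an integer $m > 4/\tau^2$. In the Galois orbit of $(\alpha_n,\beta_n)$ over $K$, the proportion of pairs that share a first or second coordinate with a given pair is at most $1/d_n + 1/d_n'$. So for large $n$ we can choose, one after another, $m$ conjugate pairs with distinct first coordinates and distinct second coordinates. Since $F_n$ has coefficients in $K$, (\ref{TAUEQ}) holds at each of them. Theorem \ref{DYSONTHM} gives
\[ 2 < m\tau^2/2 \leq 1 + (m-2)\rho_n^{-2}, \]
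which is false for large $n$. \qed

\subsection{From nondensity to finiteness}
\noindent
Assume now that $J_{\Qb}$ contains no elliptic curve. Let $Z$ be the normalization of a geometrically irreducible curve in $C \times C$ that dominates both factors. Enlarging $K$, we take $Z$ to be defined over $K$, and we write $p_1,p_2\colon Z \to C$ for the projections. For $t \in \R$, put
\[ N_t \coloneqq (t^2L_1 - 2tP + L_2)|_Z. \]
Its height at $(x,y)$ is $|tx - y|^2$, and it is nef when $t \in \Q$. For real coefficients we define intersection numbers and curvature forms by multilinearity.

The next lemma is a version of the Bogomolov conjecture with a real parameter. Its proof adapts the comparison of measures in \cite{Ullmo98,Zhang98}. Real coefficients are used in a similar way in \cite{DM24}.

\begin{lemma}
\label{CURVELEMMA}
If $Z$ is neither the diagonal nor the graph of $\iota$, then the arithmetic self-intersection $N_t^2$ is positive for every $t \in \R$.
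\end{lemma}
\begin{proof}
By continuity $N_t^2 \geq 0$. Suppose that $N_t^2 = 0$. Fix a complex place of $K$, and let
\[ T \coloneqq tp_1^* - p_2^*\colon H^0(C_{\C},\Omega^1) \to H^0(Z_{\C},\Omega^1). \]
We may regard $T$ as a $1$-form on $Z$ with values in $\Lie J_{\C}$, written locally as $\gamma(z)\,dz$.
\medskip

\noindent Step 1: We show that $T$ has rank at most $1$. We may assume $T \neq 0$. The curvature of $\Theta$ is a positive definite hermitian form $H$ on $\Lie J_{\C}$. That of $N_t$ is given by $H(\gamma,\gamma)$, so $\deg N_t > 0$.

On $Z \times Z$, let $\Lambda$ be the sum of the two pullbacks of $N_t$. Let $\Pi$ be the combination of four pullbacks of $P$ obtained by expanding $\langle tx - y, tx' - y' \rangle$. When $t$ is rational, $\Lambda \pm 2\Pi$ are positive multiples of pullbacks of $\Theta$, hence nef. By continuity, for our $t$ all triple products formed from $\Lambda + 2\Pi$ and $\Lambda - 2\Pi$ are nonnegative. These two classes add up to $2\Lambda$, and $\Lambda^3 = 6(\deg N_t)N_t^2 = 0$. So all triple products formed from $\Lambda$ and $\Pi$ vanish.

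In local coordinates $(z,z')$, the curvature matrix of $\Lambda$ is diagonal, with entries $H(\gamma(z),\gamma(z))$ and $H(\gamma(z'),\gamma(z'))$. That of $2\Pi$ is off-diagonal, with entries $H(\gamma(z),\gamma(z'))$ and its conjugate. In particular $c_1(\Lambda) \wedge c_1(\Pi) = 0$. Put
\[ N = \Lambda + \Pi, \qquad \mu = \frac{\Pi \cdot \Pi}{\Lambda \cdot \Lambda}, \qquad M = \Pi - \mu\Lambda + \OO(\phi), \]
where $\OO(\phi)$ is the trivial bundle with its metric at our place changed by a smooth function $\phi$. Then $M \cdot N = 0$. For rational parameters near $t$, the class $N = \frac12\Lambda + \frac12(\Lambda + 2\Pi)$ is nef with ample underlying bundle. So Theorem \ref{HODGETHM} and continuity give $M^2N \leq 0$ for all $\phi$.

Equality holds when $\phi = 0$, so the term of $M^2N$ that is linear in $\phi$ must vanish identically. This says that $c_1(\Pi)^2 = \mu\, c_1(\Lambda)^2$, that is,
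\[ |H(\gamma(z),\gamma(z'))|^2 = -4\mu\, H(\gamma(z),\gamma(z))\,H(\gamma(z'),\gamma(z')). \]
Setting $z = z'$ gives $-4\mu = 1$. By the case of equality in the Cauchy-Schwarz inequality, all values of $\gamma$ lie on one line. Thus $T$ has rank $1$.
\medskip

\noindent Step 2: The operator $p_{1*}p_2^*$ is induced by an endomorphism of $J$. By Step 1, it has the real eigenvalue $t\deg p_1$ with multiplicity at least $g-1$ on $H^0(C_{\C},\Omega^1)$, and hence with multiplicity at least $2g-2$ on $H^1(C(\C),\C)$. Its characteristic polynomial on the latter space has rational coefficients and degree $2g < 2(2g-2)$. So $t$ is rational, say $t = a/b$.

By Step 1 again, the image of $Z$ under $(x,y) \mapsto aj(x) - bj(y)$ is a point or a translate of an elliptic curve. Our hypothesis excludes the latter, so $T = 0$. Then $p_1$ and $p_2$ have the same composite with the canonical map of $C$. Hence $p_2 = p_1$ or $p_2 = \iota p_1$, a contradiction.
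\end{proof}

\begin{proof}[Proof of Theorem \ref{THM2}]
The sets $\Ss(\kappa)$ shrink as $\kappa$ increases, and by Theorem \ref{THM1} they eventually lie on finitely many irreducible curves. It is enough to show that each such curve, other than the diagonal and the graph of $\iota$, meets some $\Ss(\kappa)$ in a finite set.
\medskip

\noindent Case 1: The curve is a fiber, say $\{x_0\} \times C$. Choose a small $\theta > 0$ with $\cos 2\theta > \kappa_g$. If the fiber meets $\Ss(\cos\theta)$ in an infinite set, there is an infinite $Y \subset C(\Qb)$ whose points all make an angle less than $\theta$ with the same one of $\pm x_0$. Then the Zariski dense set $Y \times Y$ lies in $\Ss(\cos 2\theta)$, contradicting Theorem \ref{THM1}.
\medskip

\noindent Case 2: The curve dominates both factors. Let $Z$ be its normalization, and suppose it contains distinct points $(x_n,y_n) \in \Ss(1 - 1/n)$. Both $L_1$ and $L_2$ are ample on $Z$. Together with (\ref{BOGEQ}), this shows that $|y_n|/|x_n|$ is bounded. After passing to a subsequence, there is thus $t \in \R$ with
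\begin{equation}
\label{TEQ}
|tx_n - y_n| = o(|x_n|).
\end{equation}
By Lemma \ref{CURVELEMMA}, there is a rational $r > 0$ such that $N_{t'}^2 > 2r^2N_{t'}L_1$ on $Z$ for all $t'$ near $t$. Choose such a $t' \in \Q$ with $|t' - t| < r$. By Theorem \ref{SIUTHM} and (\ref{SMALLEQ}), we have $|t'x - y| \geq r|x|$ at all but finitely many points of $Z$. This contradicts (\ref{TEQ}).
\end{proof}

\subsection{From angles to linear relations}

\begin{proof}[Proof of Theorem \ref{THM3}]
a) Let $\kappa$ be as in Theorem \ref{THM2}. If $x,y$ are nontorsion and $(x,y) \notin \Ss(\kappa)$, then
\[ |ax+by|^2 \geq (1-\kappa)(a^2|x|^2 + b^2|y|^2) \geq (1-\kappa)e_0^2(a^2+b^2). \]

\noindent b) Since $\End J_{\Qb} = \Z$, each proper algebraic subgroup of $J^2$ is killed by a map $(u,v) \mapsto au + bv$ with $(a,b) \in \Z^2$ nonzero. If $(j(x),j(y))$ differs from a point of such a subgroup by a point of norm at most $\epsilon$, then $(2g-2)^2|ax+by|^2 \leq \epsilon^2(a^2+b^2)$. For small $\epsilon$, part a) confines $(x,y)$ to a finite set, the diagonal, the graph of $\iota$, and the fibers over the finitely many torsion points.
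\end{proof}

\begin{proof}[Proof of Theorem \ref{THM4}]
The reduction to a linear relation is that of \cite{VV26}. Let $D$ be a $K$-rational divisor of degree $1$. As $J(K)$ is finite, the image of $[x - D]$ in $J(\Qb) \otimes \R$ is our vector $x$. For $(x,y) \in C(\Qb)^2$, consider the subgroup
\[ \Gamma_{x,y} \coloneqq \{(e_1,e_2) \in \Z^2 : e_1[x-D] + e_2[y-D] \in J(K)\}. \]
It does not contain $(1,0)$: otherwise $x$ would be linearly equivalent to all of its conjugates, and hence $K$-rational.

Fix positive integers $e_1,e_2$, and let $\psi\colon C \times C \to J$ send $(x,y)$ to $e_1[x-D] + e_2[y-D]$. Extend $\psi$ to smooth proper models over a ring of $S$-integers. Suppose a prime $\mathfrak{p} \notin S$ factors as $\mathfrak{P}_1^{e_1}\mathfrak{P}_2^{e_2}$, with residue degrees $1$, in the residue field of a closed point $z$. Then the divisor $z$ reduces modulo $\mathfrak{p}$ to one of the form $e_1\bar{x} + e_2\bar{y}$. So $\psi(\bar{x},\bar{y})$ is the reduction of $[z - (e_1+e_2)D] \in J(K)$. The inverse image under $\psi$ of the finitely many sections $J(K)$ is a scheme of finite type. If $(e_1,e_2)$ is not unlikely, this scheme has points over infinitely many primes, so its generic fiber is nonempty. Thus $(e_1,e_2) \in \Gamma_{x,y}$ for some $(x,y)$, and $e_1x + e_2y = 0$ in $J(\Qb) \otimes \R$.

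Suppose also that $e_1 \neq e_2$. Then either $x$ and $y$ are both torsion, or both are nontorsion and $y \notin \{x,\iota x\}$. (In the hyperelliptic case, $\iota x = -x$ as vectors.) By Theorem \ref{THM3}a), the pair $(x,y)$ lies in a finite set that is independent of $(e_1,e_2)$. The corresponding groups $\Gamma_{x,y}$, together with $\{e_1 = e_2\}$, are the required subgroups.

Finally, finitely generated commutative groups are residually finite. So there is $m \in \Z^+$ such that $(1,0) \notin \Gamma + m\Z^2$ for each of these subgroups $\Gamma$, which gives the last assertion.
\end{proof}

\begin{thebibliography}{DGH21}

\bibitem[BG06]{BG06} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}. Cambridge University Press, 2006.

\bibitem[BH15]{BH15} M. Bays and P. Habegger, \emph{A note on divisible points of curves}. Trans. Amer. Math. Soc. 367 (2015), 1313--1328.

\bibitem[Bo82]{Bombieri82} E. Bombieri, \emph{On the Thue-Siegel-Dyson theorem}. Acta Math. 148 (1982), 255--296.

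\bibitem[DGH21]{DGH21} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell-Lang for curves}. Ann. of Math. (2) 194 (2021), 237--298.

\bibitem[dJ18]{deJong18} R. de Jong, \emph{N\'eron-Tate heights of cycles on Jacobians}. J. Algebraic Geom. 27 (2018), 339--381.

\bibitem[DM24]{DM24} L. DeMarco and N.M. Mavraki, \emph{Elliptic surfaces and intersections of adelic $\R$-divisors}. J. Eur. Math. Soc. 26 (2024).

\bibitem[EV84]{EV84} H. Esnault and E. Viehweg, \emph{Dyson's lemma for polynomials in several variables (and the theorem of Roth)}. Invent. Math. 78 (1984), 445--490.

\bibitem[HP16]{HP16} P. Habegger and J. Pila, \emph{O-minimality and certain atypical intersections}. Ann. Sci. \'Ec. Norm. Sup\'er. (4) 49 (2016), 813--858.

\bibitem[K\"u21]{Kuhne21} L. K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, \url{https://arxiv.org/abs/2101.10272}.

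\bibitem[La88]{Lang88} S. Lang, \emph{Introduction to Arakelov theory}. Springer-Verlag, 1988.

\bibitem[Mu65]{Mumford65} D. Mumford, \emph{A remark on Mordell's conjecture}. Amer. J. Math. 87 (1965), 1007--1016.

\bibitem[R\'e00]{Remond00} G. R\'emond, \emph{In\'egalit\'e de Vojta en dimension sup\'erieure}. Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 29 (2000), 101--151.

\bibitem[R\'e09]{Remond09} \bysame, \emph{Intersection de sous-groupes et de sous-vari\'et\'es. III}. Comment. Math. Helv. 84 (2009), 835--863.

\bibitem[Ul98]{Ullmo98} E. Ullmo, \emph{Positivit\'e et discr\'etion des points alg\'ebriques des courbes}. Ann. of Math. (2) 147 (1998), 167--179.

\bibitem[Vi09]{Viada09} E. Viada, \emph{Nondense subsets of varieties in a power of an elliptic curve}. Int. Math. Res. Not. 2009, 1213--1246.

\bibitem[Vo91]{Vojta91} P. Vojta, \emph{Siegel's theorem in the compact case}. Ann. of Math. (2) 133 (1991), 509--548.

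\bibitem[Vo92]{Vojta92} \bysame, \emph{A generalization of theorems of Faltings and Thue-Siegel-Roth-Wirsing}. J. Amer. Math. Soc. 5 (1992), 763--804.

\bibitem[VV26]{VV26} B. Viray and I. Vogt, \emph{Likely and unlikely ramification of algebraic points on curves}, \url{https://arxiv.org/abs/2610.17262}.

\bibitem[Wi22]{Wilms22} R. Wilms, \emph{On arithmetic intersection numbers on self-products of curves}. J. Algebraic Geom. 31 (2022), 397--424.

\bibitem[Yu08]{Yuan08} X. Yuan, \emph{Big line bundles over arithmetic varieties}. Invent. Math. 173 (2008), 603--649.

\bibitem[Yu21]{Yuan21} \bysame, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, \url{https://arxiv.org/abs/2108.05625}.

\bibitem[Yu25]{Yuan25} \bysame, \emph{On Vojta's proof of the Mordell conjecture}, preprint, 2025.

\bibitem[YYZ26]{YYZ26} J. Yu, X. Yuan and S. Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, preprint, 2026.

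\bibitem[YZ17]{YZ17} X. Yuan and S. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}. Math. Ann. 367 (2017), 1123--1171.

\bibitem[YZ21]{YZ21} \bysame, \emph{Adelic line bundles on quasi-projective varieties}, \url{https://arxiv.org/abs/2105.13587}.

\bibitem[Zh93]{Zhang93} S. Zhang, \emph{Admissible pairing on a curve}. Invent. Math. 112 (1993), 171--193.

\bibitem[Zh95]{Zhang95} \bysame, \emph{Small points and adelic metrics}. J. Algebraic Geom. 4 (1995), 281--300.

\bibitem[Zh98]{Zhang98} \bysame, \emph{Equidistribution of small points on abelian varieties}. Ann. of Math. (2) 147 (1998), 159--165.

\bibitem[Zh10]{Zhang10} \bysame, \emph{Gross-Schoen cycles and dualising sheaves}. Invent. Math. 179 (2010), 1--73.

\end{thebibliography}
\end{document}
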